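# Construction of the Moduli Space of Semistable Sheaves on a Compact Kähler Manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the coarse moduli space of Gieseker semistable sheaves on an arbitrary compact Kähler manifold as a Hausdorff complex space, by gluing analytic GIT quotients of Kuranishi spaces. For torsion-free sheaves with fixed Chern character we prove that it is compact. This gives a modular complex-analytic compactification of the moduli space of stable bundles in every dimension and rank.

**Contents.** 1. Introduction. 2. Bounded sets and deformation complexes. 3. Kuranishi local models. 4. Gluing local models. 5. Sequences of stable reflexive sheaves. 6. Compactness.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$. The Hilbert polynomial of a coherent sheaf $E\neq0$ is
$$P_E(m)=\int_X\operatorname{ch}(E)\,e^{m\omega}\operatorname{td}(X),$$
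and $p_E$ denotes its monic multiple. The sheaf is *semistable* if it is pure and $p_F(m)\le p_E(m)$ for $m\gg0$ whenever $0\ne F\subsetneq E$. It is *stable* if the inequality is always strict. The semistable sheaves with a given $p_E$ form an abelian category of finite length, whose semisimple objects are called *polystable*. We write $\operatorname{gr}E$ for the sum of the Jordan–Hölder factors of $E$. Sheaves with isomorphic $\operatorname{gr}$ are *S-equivalent*.

If $[\omega]$ is the class of an ample line bundle, the S-equivalence classes form a projective moduli space, by the work of Gieseker, Maruyama and Simpson (see [HuL]). The construction presents all the sheaves as quotients of one vector bundle, using the ample line bundle. For an arbitrary Kähler class on a projective manifold, moduli spaces were obtained, for example, in [GRT] for threefolds and in [GT] for rank two. On non-algebraic manifolds there are compact moduli spaces of stable sheaves on certain surfaces [To1], and moduli spaces of slope-polystable vector bundles [BuS], which are usually non-compact.

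Greb and Toma [GT] pose the existence of a moduli space of semistable sheaves on a general compact Kähler manifold as an open question. Teleman [Te, §3.2] had raised the problem of finding a complex-geometric compactification of the moduli space of stable bundles on such a manifold. We solve both problems.

A *family* over a complex space $S$ is an $S$-flat coherent sheaf on $X\times S$. Fix $v\in H^{2*}(X,\mathbb Q)$, and let $\mathscr M$ be the set of S-equivalence classes of semistable sheaves with Chern character $v$. Their supports may have any dimension.

**Theorem A.** *The set $\mathscr M$ has the structure of a Hausdorff complex space which makes it a coarse moduli space. That is, every family of semistable sheaves with Chern character $v$ induces a holomorphic map to $\mathscr M$, and $\mathscr M$ is universal for this property.*

To describe the local structure, write a polystable sheaf as $E=\bigoplus V_j\otimes F_j$, with the $F_j$ stable and pairwise non-isomorphic. Its automorphism group is $K^{\mathbb C}=\prod GL(V_j)$.

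**Theorem B.** *There are a ball $B\subset\operatorname{Ext}^1(E,E)$ around $0$ and an equivariant holomorphic map $\kappa\colon B\to\operatorname{Ext}^2(E,E)$, with the Yoneda square as leading term, such that the following hold for $Z=\kappa^{-1}(0)$.*

1. *$Z$ carries a family $\mathscr F$ of semistable sheaves with $\mathscr F_0=E$.*
2. *$\mathscr F_x$ is polystable if and only if the orbit $K^{\mathbb C}x$ is closed.*
3. *The map $x\mapsto[\mathscr F_x]$ induces a biholomorphism from $K^{\mathbb C}Z/\!\!/K^{\mathbb C}$ onto an open neighborhood of $[E]$ in $\mathscr M$.*

The method comes from Fan's construction of the moduli space of Higgs bundles on a Riemann surface [Fa]. One matches closed orbits in an equivariant Kuranishi slice with polystable objects, and then glues the quotients of the slices. Two changes are needed here. Since our sheaves are singular, Dolbeault operators are replaced by the superconnections of Block [Bl] and Bismut–Shen–Wei [BSW]. Since the Yang–Mills flow detects slope stability rather than Gieseker stability, we show instead that the Kuranishi map is a fully faithful exact functor on small quiver representations. For projective manifolds, where the moduli space is already available, a description of this kind is due to Toda [Tod].

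**Theorem C.** *If $v$ has positive rank, then $\mathscr M$ is compact.*

The slope-stable vector bundles form an open subset of $\mathscr M$, so this answers Teleman's problem. Theorem C follows from Theorem A, Toma's semistable reduction theorem [To3], and a boundedness statement. We know of no published proof of the last in this generality, so we give one in Section 5. There we describe the sheaves near an Uhlenbeck limit by meromorphic cocycles and put the cocycles in a finite-dimensional slice.

That section borrows three ideas. The use of loop groups goes back to Atiyah [At]. The auxiliary data imitate the traces of forms in Barlet's cycle space [Ba]. Finite dimensionality comes from a compact operator, as in Douady [Do]. For Kähler surfaces, see also Zhou's recent study [Zh] of algebraic limits of Hermitian–Yang–Mills connections, which we do not use.

As in [Fa], all complex spaces are reduced, including those in the universal property. We do not prove compactness for sheaves of rank zero.

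## 2. Bounded sets and deformation complexes

### 2.1. Bounded sets

A set of sheaves is *bounded* if its members occur among the fibers, over a compact subset of some $S$, of a coherent sheaf on $X\times S$. We use the following results of Toma.

**Theorem 2.1** ([To2], [To4], and [To3, Theorem 4.1] for (4)).

1. *Semistability is Zariski open in families. For a family over $S$, the relative Quot space of quotients with a given Hilbert polynomial is proper over $S$.*
2. *A bounded set has finitely many Chern characters. Kernels of morphisms between members of bounded sets form a bounded set, and so do extensions.*
3. *A set of pure $d$-dimensional quotients of members of a bounded set is bounded, provided the coefficients of $m^d$ and $m^{d-1}$ in their Hilbert polynomials are bounded above.*
4. *Let $S$ be a connected manifold, $C\subset S$ compact, and $\mathscr G$ a coherent sheaf on $X\times S$ with semistable general fiber. There are a proper modification $S'\to S$ and a family over $S'$ whose fibers above $C$ are semistable, and which agrees with $\mathscr G$ above the locus where $\mathscr G$ is flat with semistable fibers.*

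### 2.2. Superconnections

Let $\mathbb E$ be a smooth graded vector bundle concentrated in finitely many degrees $\le0$. A *superconnection* is an operator $A$ of total degree one on $\Omega^{0,*}(\mathbb E)$ satisfying the Leibniz rule for $\bar\partial$. Write $A=\sum A_q$, where $A_q$ raises the form degree by $q$. We call $A$ *integrable* if $A^2=0$. It *represents* a sheaf $F$ if the resulting complex of sheaves has cohomology $F$, in degree $0$ only. The following facts are proved in [Bl] and [BSW, Chapters 5–6].

* An integrable $A$ is locally gauge equivalent to $\bar\partial+d$, with $d$ a holomorphic differential on a trivial graded bundle.
* Every coherent sheaf on $X$ is represented by some $A$.
* If $A,A'$ represent $F,F'$, the elliptic complex $\Omega^{0,*}(\operatorname{Hom}(\mathbb E,\mathbb E'))$ computes $\operatorname{Ext}^*(F,F')$.

We also use Henkin's homotopy operator [Ra]. On a smooth bounded strictly pseudoconvex domain in $\mathbb C^n$, let $\mathfrak B$ be the Banach algebra of $(0,*)$-forms $f$ such that $f$ and $\bar\partial f$ are continuous on the closure. There is a bounded operator $h_0$ of degree $-1$ on $\mathfrak B$ such that $p_0=1-\bar\partial h_0-h_0\bar\partial$ is a projection onto the holomorphic functions. The operator $h_0$ improves interior regularity.

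Let $(S,0)\subset(\mathbb C^m,0)$ be a germ. We call a form $a(s)$ on $X$ *holomorphic in $s\in S$* if it is the restriction of a jointly smooth form that is holomorphic in $s\in\mathbb C^m$.

**Proposition 2.2.** *Let $A$ represent $F$.*

1. *If $a(s)$ is holomorphic in $s\in S$, $a(0)=0$, and each $A+a(s)$ is an integrable superconnection, then near $0$ these represent the fibers of a family.*
2. *Near $0$, the fibers of every family $\mathscr G$ with $\mathscr G_0\cong F$ are represented in this way.*

*Proof.* Let $\mathscr A^q$ be the sheaf on $X\times\mathbb C^m$ of smooth $(0,q)$-forms along $X$ that are holomorphic in $s$. Smooth functions are flat over holomorphic ones [Ma]. The Dolbeault complex in $s$ is thus a finite right resolution of $\mathscr A^q$ by flat modules, so $\mathscr A^q$ is flat. Consequently $0\to\mathscr O\to\mathscr A^0\to\dots\to\mathscr A^n\to0$ stays exact under tensor products. Put $\mathscr A_S^q=\mathscr A^q\otimes\mathscr O_{X\times S}$. A section of this sheaf that vanishes pointwise is zero, by Theorem B of Cartan with Fréchet coefficients [Bu].

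(1) On a small ball we may assume $A=\bar\partial+d$. Put $b=[d,\cdot]$ and $D=\bar\partial+b$. The operator $bh_0$ is nilpotent. With $h=h_0(1+bh_0)^{-1}$ we have
$$p:=1-Dh-hD=p_0(1+bh_0)^{-1},$$
again a projection onto holomorphic matrices. The implicit function theorem gives $c=1+\eta$ of degree $0$ and a holomorphic matrix $\delta$ of degree $1$ such that
$$\eta=-h(ac-c\delta),\qquad p(ac-c\delta)=0.$$
They depend holomorphically on $s$, and $\eta,\delta$ vanish at $s=0$. The first equation shows that $c$ is smooth in the interior.

For $s\in S$ put $\beta=(A+a)c-c(A+\delta)$ and $\epsilon=(d+\delta)^2$. The two equations give $\beta=hD\beta$ and $pD\beta=0$. Integrability gives $D\beta+\epsilon=-w$, where $w=a\beta+\beta\delta+\eta\epsilon$. Hence $\beta=-hw$ and $\epsilon=-pw$, which forces $\beta=\epsilon=0$ for small $s$.

So $(\mathscr A^*_S\otimes\mathbb E,A+a)$ is locally quasi-isomorphic to the complex of free $\mathscr O_{X\times S}$-modules with differential $d+\delta$. At $s=0$ this complex is exact in negative degrees. By the local flatness criterion, near $s=0$ it resolves an $S$-flat sheaf, compatibly with restriction to fibers.

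(2) We work with germs along $X\times\{0\}$. The complex $(\mathbb E,A_0)$ resolves $F\otimes C^\infty_X$, and $A_1$ induces $\bar\partial$ on it. Lift the augmentation to $\mathbb E^0\otimes\mathscr A^0_S\to\mathscr G\otimes\mathscr A_S^0$ by a partition of unity. The lift is surjective by Nakayama's lemma. Its kernel is finitely generated, because $\mathscr G$ has local free resolutions. By flatness, the kernel is $S$-flat and restricts to the original kernel. Repeating this step, we lift $(\mathbb E,A_0)$ to a resolution of $\mathscr G\otimes\mathscr A^0_S$.

By the comparison theorem for resolutions, $\bar\partial$ lifts to an operator $A_1$ with $[A_0,A_1]=0$. For $q\ge2$ we solve inductively
$$[A_0,A_q]=-\sum_{0<j<q}A_jA_{q-j}.$$
The right side is an $[A_0,\cdot]$-cocycle of degree $2-q$ in $\operatorname{End}\mathbb E$, and for $q=2$ it induces $-\bar\partial^2=0$ on cohomology. So it is a coboundary. For each $q\geq1$, two solutions at $s=0$ differ by a coboundary, and coboundaries lift. We may therefore keep the given $A_q$ at $s=0$.

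The lifted resolution is locally homotopy equivalent to a holomorphic one tensored with $\mathscr A_S^0$. So it remains a resolution on nearby fibers, and $\sum A_q(s)$ represents $\mathscr G_s$. ∎

## 3. Kuranishi local models

### 3.1. Kuranishi maps

Let $F_1,\dots,F_l$ be coherent sheaves, represented by superconnections on Hermitian bundles $\mathbb E_j$. For Hermitian vector spaces $V=(V_j)$, the direct sum $A$ on $\bigoplus V_j\otimes\mathbb E_j$ represents $F_V=\bigoplus V_j\otimes F_j$. Its deformation complex is
$$L=\bigoplus_{j,j'}\operatorname{Hom}(V_j,V_{j'})\otimes\Omega^{0,*}(\operatorname{Hom}(\mathbb E_j,\mathbb E_{j'})),\qquad D=[A,\cdot].$$
The operators $D$, $D^*$, the Green operator $G$ and the harmonic projection $H$ act on the second factors only. We use Sobolev $L^2_k$-norms with $k>n+1$.

For small $x$ in the harmonic space $\mathbf H^1\cong\operatorname{Ext}^1(F_V,F_V)$, let $\theta(x)$ be the unique small solution of
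$$\theta=x-D^*G(\theta^2).\tag{3.1}$$
It is the sum of the series with $\theta_1=x$ and $\theta_q=-D^*G\sum_{0<j<q}\theta_j\theta_{q-j}$. It is smooth by elliptic regularity, and $D^*\theta=0$, $H\theta=x$.

Put $\kappa(x)=H(\theta^2)$ and $w(x)=(A+\theta)^2=D\theta+\theta^2$. From (3.1),
$$w=\kappa+D^*G(w\theta-\theta w).$$
Thus $w=0$ if and only if $\kappa=0$. The *Kuranishi space* is $Z=Z_V=\kappa^{-1}(0)$, inside the ball $B\subset\mathbf H^1$ of small radius $\rho$. By Proposition 2.2, the $A+\theta(x)$ represent the fibers of a family $\mathscr F$ over $Z$. We always bound $\dim V=\sum\dim V_j$ in advance and use one radius $\rho$ for all such $V$.

**Proposition 3.1.** *For small $\rho$ the following hold.*

1. *Every integrable $A+a$ with $a$ small represents $\mathscr F_{x(a)}$, where $x(a)$ is holomorphic in $a$ and $x(0)=0$.*
2. *If $\mathscr G$ is a family over $S$ and $\mathscr G_{s_0}\cong\mathscr F_x$ for some $x\in Z$, there is a holomorphic germ $f\colon(S,s_0)\to(Z,x)$ with $\mathscr G_s\cong\mathscr F_{f(s)}$.*

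*Proof.* The operator $D^*D$ is invertible on $\operatorname{im}D^*$. So for small $a$ there is a unique $g$ near $1$ in $1+\operatorname{im}D^*$, holomorphic in $a$, such that $a'=g^{-1}(Dg+ag)$ satisfies $D^*a'=0$. Put $x(a)=Ha'$. If $A+a$ is integrable, then $a'$ solves (3.1), so $a'=\theta(x(a))$. The gauge transformation $g$ is smooth by elliptic regularity. This proves (1).

For (2), apply Proposition 2.2(2) to $A+\theta(x)$ and compose with $a\mapsto x(a)$, which sends $\theta(x)$ to $x$. ∎

### 3.2. The Kuranishi map as a functor

Now assume that the $F_j$ are stable and pairwise non-isomorphic, with the same $p_{F_j}$. The space
$$\mathbf H^1=\bigoplus\operatorname{Hom}(V_j,V_{j'})\otimes\operatorname{Ext}^1(F_j,F_{j'})$$
parametrizes representations of a quiver on $V$. A morphism $(V,x)\to(V',x')$ is a graded linear map $\phi$ with $\phi x=x'\phi$. The closed orbits of $K^{\mathbb C}=\prod GL(V_j)$ are those of the semisimple representations. The semisimplification $x^{ss}$ represents the unique closed orbit in $\overline{K^{\mathbb C}x}$ [LP].

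Since $\phi$ commutes with $D^*G$, the series for $\theta$ gives
$$\phi\,\theta(x)=\theta(x')\phi,\qquad \phi\, w(x)=w(x')\phi.\tag{3.2}$$
With the induced inner products, passing to a subrepresentation, a quotient or the semisimplification does not increase the norm. By (3.2), these operations preserve the Kuranishi spaces.

Also by (3.2), $\phi$ is a chain map, so $x\mapsto\mathscr F_x$ is a functor. A short exact sequence of representations gives one of complexes, hence one of sheaves. The functor is therefore exact. It kills no nonzero object, so it is faithful.

**Proposition 3.2.** *For small $\rho$, the functor $x\mapsto\mathscr F_x$ is fully faithful.*

*Proof.* A morphism $\mathscr F_x\to\mathscr F_{x'}$ is represented by a cocycle $\psi$ of degree $0$ for the differential
$$D'\psi=D\psi+\theta(x')\psi-(-1)^{|\psi|}\psi\theta(x).$$
By stability, the graded linear maps $V\to V'$ form a complement to $\operatorname{im}D$ in $\ker D$ in degree $0$. The Hodge decomposition and a perturbation argument then let us write
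$$\psi=D'\chi+\phi+\psi',\qquad \phi\text{ graded linear},\quad\psi'\in\operatorname{im}D^*.$$
The cocycle condition reads
$$\big(\theta(x')\phi-\phi\theta(x)\big)+D\psi'+\theta(x')\psi'-\psi'\theta(x)=0.$$
The first bracket is killed by $D^*$. Applying $D^*G$ gives $\psi'=-D^*G(\theta(x')\psi'-\psi'\theta(x))$, so $\psi'=0$ for small $\rho$. Then the bracket vanishes, and its harmonic part gives $x'\phi=\phi x$. ∎

**Theorem 3.3.** *For small $\rho$, every $\mathscr F_x$ is semistable and $\operatorname{gr}\mathscr F_x\cong\mathscr F_{x^{ss}}$. The sheaf $\mathscr F_x$ is polystable if and only if $K^{\mathbb C}x$ is closed. The sheaves $\mathscr F_x,\mathscr F_{x'}$ are S-equivalent if and only if $x^{ss}\cong x'^{ss}$.*

*Proof.* Semistability follows from Theorem 2.1(1). By exactness and Proposition 3.2, the rest follows once we know that simple representations give stable sheaves.

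Suppose instead that $x_i\to0$ are simple points of some $Z_V$, and that each $\mathscr F_{x_i}$ has a proper nonzero quotient $Q_i$ with $p_{Q_i}=p_{F_V}$. The support cycles of the $Q_i$ have bounded volume, hence finitely many homology classes. So we may assume that $P_{Q_i}$ is constant.

By properness of the Quot space, a subsequence converges to a proper quotient $Q$ of $F_V$ with $p_Q=p_{F_V}$. As $F_V$ is polystable, $Q\cong F_{V'}$ with $\dim V'<\dim V$. Proposition 3.1 gives $Q_i\cong\mathscr F_{x_i'}$ with $x_i'\in Z_{V'}$ for large $i$. Proposition 3.2 then gives a nonzero morphism $x_i\to x_i'$. It is injective because $x_i$ is simple, which contradicts $\dim V'<\dim V$. ∎

### 3.3. The local models

By (3.2), $K^{\mathbb C}Z\cap B=Z$. Thus $K^{\mathbb C}Z$ is a closed analytic subset of $K^{\mathbb C}B$, and $Z$ is open in it. The open set $K^{\mathbb C}B$ is saturated for the affine quotient of $\mathbf H^1$, because every point of $B$ has a semisimplification in $B$. Analytic GIT [HL] gives a quotient
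$$\pi\colon K^{\mathbb C}Z\to\mathscr N:=K^{\mathbb C}Z/\!\!/K^{\mathbb C}.$$
The complex space $\mathscr N$ has the quotient topology, and its local holomorphic functions are the invariant ones. If $\operatorname{ch}(F_V)=v$, Theorem 3.3 shows that
$$\varphi\colon\mathscr N\to\mathscr M,\qquad\varphi(\pi(x))=[\mathscr F_x]\quad(x\in Z)$$
is well defined and injective.

## 4. Gluing local models

**Lemma 4.1.** *Let $\mathscr G$ be a family of semistable sheaves over $S$ with Chern character $v$, and let $c\colon S\to\mathscr M$ be the induced map. Then $c^{-1}(\operatorname{im}\varphi)$ is open, and $\varphi^{-1}c$ is holomorphic on it.*

*Proof.* Suppose $c(s_0)\in\operatorname{im}\varphi$. By Theorem 3.3, $\operatorname{gr}\mathscr G_{s_0}\cong\mathscr F_x$ for some $x\in Z$. The Rees construction for a Jordan–Hölder filtration gives a family over $\mathbb C$ with central fiber $\operatorname{gr}\mathscr G_{s_0}$ and all other fibers $\mathscr G_{s_0}$. Proposition 3.1(2) at $x$ therefore yields $x'\in Z$ with $\mathscr F_{x'}\cong\mathscr G_{s_0}$. The same proposition at $x'$ yields a holomorphic map $f$ near $s_0$ with $c=\varphi\pi f$. ∎

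*Proof of Theorems A and B.* Let $\varphi,\varphi'$ be two of the maps of §3.3, and put $O=\varphi'^{-1}(\operatorname{im}\varphi)$. Apply Lemma 4.1 to the family over $Z'$ and translate by the group. We find that $\pi'^{-1}(O)$ is open and that $\varphi^{-1}\varphi'\pi'$ is holomorphic on it. Hence $O$ is open and $\varphi^{-1}\varphi'$ is holomorphic. So the maps $\varphi$, for all choices made in Section 3, form an atlas. By Lemma 4.1, families induce holomorphic maps.

Take two non-isomorphic polystable sheaves with Chern character $v$. Using one list of stable sheaves, write them as $F_V$ and $F_{V'}$, where $V$ and $V'$ have different dimension vectors. For small $\rho$ their charts are disjoint, by Theorem 3.3. Thus $\mathscr M$ is Hausdorff.

Finally, consider a map from isomorphism classes of semistable sheaves to a complex space that is holomorphic on every family. The Rees families show that it factors through $\mathscr M$. The resulting map is holomorphic, since its composition with each $\varphi\pi$ is. Theorem B follows from the construction and Theorem 3.3. ∎

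**Lemma 4.2.** *The space $\mathscr M$ is Lindelöf.*

*Proof.* There are countably many smooth graded bundles on $X$. On each, the superconnections representing semistable sheaves with Chern character $v$ form a second countable space. Its map to $\mathscr M$ is continuous, by Proposition 3.1(1) with $l=1$, $V_1=\mathbb C$, and Theorem A. The images cover $\mathscr M$. ∎

## 5. Sequences of stable reflexive sheaves

Assume $n\ge2$. For a sheaf of rank $r$ put $\Delta=(2rc_2-(r-1)c_1^2)\cdot[\omega]^{n-2}$. Theorem C requires the following.

**Theorem 5.1.** *Let $E_i$ be slope-stable reflexive sheaves with the same rank $r$, the same $c_1$, and $\Delta(E_i)$ bounded. Then a subsequence is bounded.*

### 5.1. Uhlenbeck limits

By Bando and Siu [BS], $\Delta(E_i)\geq 0$, and $E_i$ has a Hermitian–Einstein metric on its locally free locus. The curvatures are uniformly bounded in $L^2$. The monotonicity formula and $\varepsilon$-regularity hold for these singular connections [Ti, TT], so Uhlenbeck compactness applies (see also [CW]).

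After passing to a subsequence, we obtain a closed set $\Sigma$ of finite $(2n-4)$-dimensional Hausdorff measure and a holomorphic bundle $E_\infty$ on $X^\circ=X\setminus\Sigma$. On each compact subset of $X^\circ$, the $E_i$ are eventually locally free and smoothly identified with $E_\infty$, and their Chern connections converge smoothly. By [BS, Theorem 2], $E_\infty$ extends to a reflexive sheaf on $X$.

Let $\mathfrak U$ be a Banach space of gauge parameters; it is zero unless stated otherwise. A *system* in a Banach space is a sequence of holomorphic maps $b_i(u)$, defined for large $i$ on a fixed ball around $0\in\mathfrak U$, with a limit $b_\infty$ as $(i,u)\to(\infty,0)$. We usually suppress $(i,u)$.

Given a system $y$, we call $b$ *$y$-holomorphic* if $b=\beta(y)$ for a single holomorphic germ $\beta$ at $y_\infty$. Functions on an open set, indexed by $(i,u)$, are *convergent* if locally they form a system in the supremum norm. They are *$y$-holomorphic* if these local systems are.

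Several arguments apply to both notions, and *good* will stand for either one. We use two properties.

* **(G1)** Holomorphic maps of Banach spaces preserve goodness. Good holomorphic functions are good in the Banach space of bounded holomorphic functions on any relatively compact open subset. For this, use a partition of unity and the Bergman projection.
* **(G2)** Holomorphic functions that are good outside a *thin* set are good everywhere. Here a closed subset of an $N$-dimensional complex manifold is thin if its $(2N-1)$-measure vanishes. Indeed, every point lies on a small disc whose boundary misses the set [Sh], and Cauchy's formula applies to its translates.

A *convergent frame* consists of holomorphic frames of the $E_i$ converging to a frame of $E_\infty$. A *good atlas* is a set of convergent frames covering $X^\circ$ with good transition matrices. Sections are called good if their coordinates in the atlas are good.

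**Lemma 5.2.** *Let $C\subset X^\circ$ be a Stein compact set in a coordinate chart. Every holomorphic frame $e_\infty$ near $C$ is the limit of a convergent frame near $C$. Given a good atlas, this frame can be chosen good.*

*Proof.* For the first claim, regard $e_\infty$ as a smooth frame $\tilde e$ of $E_i$. For the second, put $\tilde e=\sum\chi_as_a(s_{a,\infty}^{-1}e_\infty)$, using a partition of unity $\chi_a$ for the atlas $s_a$. Write $\bar\partial\tilde e=\tilde e\alpha$. Then $\alpha$ is good in $\mathfrak B$ on a strictly pseudoconvex neighborhood of $C$, its limit is $0$, and $\bar\partial\alpha+\alpha\wedge\alpha=0$.

Solve $c=1-h_0(\alpha c)$. The form $\beta=\bar\partial c+\alpha c$ satisfies $\beta=-h_0(\alpha\wedge\beta)$, so it vanishes. Take $e=\tilde ec$. ∎

### 5.2. Birkhoff frames

A *box* is a coordinate polydisc
$$U=\{|z_1|,|z_2|<1+\varepsilon\}\times\mathbb D,\qquad t\in\mathbb D\subset\mathbb C^{n-2},$$
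with coordinates extending past $\overline U$, and with the following further properties and data. The *walls* $W_j=U\cap\{|z_j|>1-\varepsilon\}$ have closures in $X^\circ$. Frames $e^j_\infty$ are given near $\overline W_j$, and their transition matrix is within $1/4$ of the identity on $\overline W_1\cap\overline W_2$.

Let $e^j$ be convergent frames on $W_j$ tending uniformly to $e^j_\infty$. Fix $(i,u)$ near $(\infty,0)$ and write $E=E_i$. Its singular set in $U$ has dimension at most $n-3$ and is proper over $\mathbb D$.

**Lemma 5.3.** *There are a monic polynomial $f_1(z_2,t)$ in $z_2$, with roots in $|z_2|\le1-\varepsilon$, and a frame $s^1$ of $E$ on $U\setminus\{f_1=0\}$, such that:*

1. *$\gamma=(e^1)^{-1}s^1$ extends invertibly to $|z_1|>1-\varepsilon$, with value $1$ at $z_1=\infty$;*
2. *$\sigma^1=f_1s^1$ is holomorphic on $U$, and $\det s^1$ extends to a frame of $\det E$.*

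*Proof.* For $(z_2,t)$ outside an analytic set of codimension at least two, $E$ has a frame $\mathbf v$ near the disc $|z_1|\le1$. Write $e^1=\mathbf vg$. Let $\Pi$ be the projection onto the Hardy space of $|z_1|=1$, and consider the Toeplitz operator $T=\Pi g^{-1}$ on that space.

Where $T$ is invertible, there is a unique Birkhoff factorization $g=M\gamma^{-1}$ with $\gamma(\infty)=1$, and $M=T^{-1}1$ [PS, Chapter 8]. Set $s^1=\mathbf vM$, which does not depend on $\mathbf v$.

For $|z_2|>1-\varepsilon$ we may take $\mathbf v=e^2$, and then $T$ is invertible. So $T$ is a Fredholm family of index zero. Its determinant divisor extends across the excluded set by the Remmert–Stein theorem. Let $f_1$ be the Weierstrass polynomial of this divisor.

Cramer's rule and reflexivity show that $f_1s^1$ is holomorphic. The scalar loop $\det g$ has winding number zero, so it always has a Birkhoff factorization. This gives the claim on $\det s^1$. It follows that $s^1$ is a frame wherever $f_1\ne0$. ∎

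Interchanging the indices gives $f_2(z_1,t)$, $s^2$ and $\sigma^2$. Note that $s^1$ is a frame on $W_2$, and $s^2$ is a frame on $W_1$.

If $e^1,e^2$ are good, these two frames on the walls are good as well. Indeed, with $\mathbf v=e^2$, the matrix $M$ is good in the Hardy space by (G1). Hence $\gamma$ is good for $|z_1|>1$, and Cauchy's formula applies to $M=g\gamma$.

### 5.3. Moments

Let $S_t=\{|z_1|,|z_2|\le1\}\times\{t\}$. For generic $t$, the sheaf $E$ is locally free near $S_t$ and has a holomorphic connection $\nabla$ there. For a frame $v$, let $\nabla_v$ be the connection making $v$ parallel. For frames $v^j$ on $W_j$ and a holomorphic bivector field $\xi$ on $U$, put
$$\tau(v^1,v^2)=\operatorname{tr}\big((\nabla_{v^1}-\nabla)\wedge(\nabla_{v^2}-\nabla)\big),\qquad m_\xi(t)=\int_{|z_1|=|z_2|=1}\tau(\xi)\,dz_1\wedge dz_2.$$
We call the $m_\xi$ the *moments* of the pair. By Cauchy's theorem they do not depend on $\nabla$. We only need $\xi$ with monomial coefficients.

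Let $\nabla^*$ be a smooth connection compatible with the holomorphic structure, $K$ the $(1,1)$-part of its curvature, and $\lambda=\nabla^*-\nabla$. Then
$$\operatorname{tr}(K\wedge K)=\bar\partial\operatorname{tr}(\lambda\wedge\bar\partial\lambda).\tag{5.1}$$
For a *patched* connection $\nabla^*=\chi\nabla_{v^1}+(1-\chi)\nabla_{v^2}$, direct computation gives
$$\operatorname{tr}(\lambda\wedge\bar\partial\lambda)=\bar\partial\chi\wedge\tau,\qquad\operatorname{tr}(K\wedge K)=0.\tag{5.2}$$
If $(\chi,1-\chi)$ is subordinate to $(W_1,W_2)$, then $\int_{\partial S_t}\tau(\xi)\,\bar\partial\chi\wedge dz_1\wedge dz_2=\pm m_\xi(t)$.

**Lemma 5.4.** *The moments of a pair of convergent frames extend holomorphically to $\mathbb D$. They are convergent after passing to a subsequence.*

*Proof.* Using fixed cut-off functions, choose $\nabla^*$ equal to the Chern connection off the walls and patched for $\max|z_j|\ge1-\varepsilon/2$. The form $\operatorname{tr}(K\wedge K)$ has compact support in the $z$-directions. Over compact subsets of $\mathbb D$ it is uniformly bounded in $L^1$, by the curvature bound.

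It is also $\bar\partial$-closed as a current. Indeed, near $\operatorname{Sing}E$ its exterior derivative is a locally flat current of dimension $2n-5$ supported on a set of real dimension at most $2n-6$. Such a current is zero [Fe, 4.1.20].

By (5.1), (5.2) and Stokes' theorem,
$$m_\xi(t)=\pm\int_{S_t}\iota_\xi\operatorname{tr}(K\wedge K)\wedge dz_1\wedge dz_2$$
for generic $t$. The right side is a $\bar\partial$-closed distribution on $\mathbb D$ with locally uniform $L^1$ bounds. So $m_\xi$ is holomorphic and locally uniformly bounded. It is holomorphic in $u$ by its definition. Now apply Montel's theorem at $u=0$ and Cauchy's estimates in $u$. ∎

The next lemma is a form of Widom's variational formula [Wi].

**Lemma 5.5.** *Up to a universal nonzero factor, the moment of $(e^1,s^1)$ for $\xi=z_2^k\,\partial_1\wedge\partial_2$ is the $k$-th power sum of the roots of $f_1$.*

*Proof.* Fix a generic $t$ and a frame $\mathbf v$ near $S_t$, and take $\nabla=\nabla_{\mathbf v}$. Write $\operatorname{Res}=\frac1{2\pi\sqrt{-1}}\oint dz_1$. Let $\equiv$ denote equality modulo functions holomorphic on $|z_2|\le1$. Put
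$$J=\operatorname{Res}\operatorname{tr}(\partial_1\gamma\,\gamma^{-1}g^{-1}\partial_2g),\qquad a=-g^{-1}\partial_2g.$$
The operator $\partial_2T-(\Pi a)T=\Pi a(1-\Pi)g^{-1}$ is of trace class. Near any value of $z_2$, solve $\partial_2N=(\Pi a)N$ with an invertible initial value differing from $T$ by an operator of finite rank. Then $\det(N^{-1}T)$ defines the divisor of $f_1$.

Since $T^{-1}=M\Pi\gamma^{-1}$, we get
$$\partial_2\log f_1\equiv\operatorname{Tr}\big(\Pi a(1-\Pi)g^{-1}T^{-1}\big)=\operatorname{Tr}\big(a(\gamma\Pi\gamma^{-1}-\Pi)\big)=J.$$
The last equality uses the smooth kernel $(\gamma(z)\gamma(\zeta)^{-1}-1)/(\zeta-z)$ of $\gamma\Pi\gamma^{-1}-\Pi$.

On the other hand, $\tau=\operatorname{tr}(dg\,g^{-1}\wedge dM\,M^{-1})$. Recall that $M=g\gamma$ is holomorphic for $|z_1|\le1$ and that $\gamma=1+O(1/z_1)$. Hence
$$\operatorname{Res}\operatorname{tr}(\partial_1g\,g^{-1}\partial_2M\,M^{-1})=-\operatorname{Res}\operatorname{tr}(\gamma^{-1}\partial_1\gamma\,M^{-1}\partial_2M)=-J,$$
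$$\operatorname{Res}\operatorname{tr}(\partial_2g\,g^{-1}\partial_1M\,M^{-1})\equiv J.$$
So $\operatorname{Res}\tau(\partial_1\wedge\partial_2)\equiv-2\partial_2\log f_1$. Integrate against $z_2^k\,dz_2$. ∎

Put $q=r+1$. By Lemma 5.3(2) and Cramer's rule, $(f_1f_2)^q\tau(s^2,s^1)$ is holomorphic. Let the $2$-form $R$ be its remainder under Weierstrass division by $f_1^q$ and $f_2^q$.

Then $R/(f_1f_2)^q$ is the part of the Laurent series of $\tau$ in which both exponents are negative. So the coefficients of $R$ are universal polynomials in those of $f_1,f_2$ and finitely many moments of $(s^2,s^1)$. In particular, $R$ is holomorphic on $U$ and independent of $\nabla$. Wherever $E$ is locally free, and for any local holomorphic connection $\nabla$,
$$\tau(s^2,s^1)-\frac R{(f_1f_2)^q}\in f_1^{-q}\Omega^2+f_2^{-q}\Omega^2.\tag{5.3}$$
This holds over generic $t$ by construction. It holds over all $t$ because $\mathscr O_U/(f_1^q,f_2^q)$ is flat over $\mathbb D$.

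From now on an index $a$ denotes a box $U_a$ together with a choice of $j\in\{1,2\}$, and we write $f_a,s_a,\sigma_a$. By Lemma 5.3(2), the matrices
$$C_{ab}=f_a^r\,\sigma_a^{-1}\sigma_b=\operatorname{adj}(\sigma_a)\sigma_b/\det s_a$$
are holomorphic on $U_a\cap U_b$.

**Lemma 5.6.** *Fix a good atlas. Suppose that in each box the frames $e^1,e^2$ and the moments of $(e^1,s^1)$, $(s^2,e^2)$, $(s^2,s^1)$ are good. Then $f_a$, $R$ and $C_{ab}$ are good on their whole domains. Moreover, $s_a$ is a good frame on $U_a\cap X^\circ\cap\{f_{a,\infty}\ne0\}$.*

*Proof.* By Lemma 5.5, $\deg f_a$ is eventually constant, and $f_a$ is good by Newton's identities. Hence $R$ is good.

The matrix $f_1\gamma$ is holomorphic on $W_1$ and good on $W_1\cap W_2$. By Cauchy's formula in $z_2$, $\sigma^1$ is good on $W_1$. If a closed $z_1$-disc misses $\Sigma$, choose a good frame near it by Lemma 5.2. Cauchy's formula in $z_1$ shows that $\sigma^1$ is good near that disc. The remaining discs fill a thin set, so $\sigma^1$ is good on $U\cap X^\circ$ by (G2).

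By (G2) again, $\det s^1$ is good there. Its limit is nowhere zero, by Hurwitz's theorem on the connected set $U\cap X^\circ$. This proves the last assertion. It also shows that $C_{ab}$ is good off $\Sigma$, hence everywhere. ∎

### 5.4. A finite atlas

**Lemma 5.7.** *After passing to a subsequence, there are a finite open cover of $X$ and, for each member $N$, finitely many boxes containing $\overline N$, with the following properties. The boxes have convergent frames $e^j$ near their closed walls, and all $f_a,R,C_{ab}$ are convergent. The limits $f_{a,\infty}$ belonging to $N$ have no common zero in $N\setminus\Sigma$.*

*Proof.* Fix $x_0\in X$. In local coordinates, some complex $2$-plane through $x_0$ meets $\Sigma$ in a set of length zero [Sh]. So this plane contains a bidisc centered at $x_0$ whose boundary misses $\Sigma$. The double dual of the restriction of $E_\infty$ to the plane is locally free, hence trivial near the closed bidisc. Extend a trivialization from the plane to thin walls by Cartan's Theorem B. Taking $\mathbb D$ small gives a box around $x_0$.

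Choose small neighborhoods $N\Subset N'$ of $x_0$, and let $x\in N'\setminus\Sigma$. Almost every complex line through $x$ misses $\Sigma$, since the radial projection of $\Sigma$ to $\mathbb P^{n-1}$ has measure zero. After a small linear change of coordinates, the $z_1$-disc through $x$ misses $\Sigma$. The big Birkhoff cell is dense among loops of winding number zero [PS]. So after a small change of $e^1_\infty$, the limiting Toeplitz operator of that disc is invertible.

These conditions on $x$ are open. Countably many boxes containing $\overline{N'}$ therefore serve all $x\in N'\setminus\Sigma$. Choose convergent wall frames by Lemma 5.2. Lemmas 5.4 and 5.6 and a diagonal argument make all the data convergent.

In a box serving $x$, the polynomials $f_1$ eventually have no zeros on a fixed neighborhood of $x$. Hence $f_{1,\infty}(x)\ne0$. By the Noetherian property on $\overline N$, finitely many boxes suffice. Finally, cover $X$ by finitely many sets $N$. ∎

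For each box let $U'$ be the set $N$ to which it belongs. Let $\mathfrak U$ be the product, over all walls $W$, of the Banach algebras of matrix Laurent series in $(z,t)$ with norm $\sum_\alpha|c_\alpha|\sup_W|(z,t)^\alpha|$. Replace the wall frames $e_i$ by
$$e_i(u)=e_i\cdot(1+u).$$
Let $y$ be the list of all $f_a|_{U_a'}$, $R|_{U'}$ and $C_{ab}|_{U'_a\cap U'_b}$. By Lemmas 5.4 and 5.6, it is a system in a product of spaces of bounded holomorphic functions.

The frames $s_a$ on $O_a=U'_a\cap\{f_{a,\infty}\ne0\}$ have $y$-holomorphic transition matrices. The $O_a$ cover $X^\circ$, so we obtain a $y$-holomorphic atlas. The following lemma is the reason for including $R$ in $y$.

**Lemma 5.8.** *The moments of a pair of $y$-holomorphic frames on the walls of a box are $y$-holomorphic on all of $\mathbb D$.*

*Proof.* Let $\Gamma$ be the union, over all boxes, of the sets $\overline{U'}\cap\{f_{1,\infty}=f_{2,\infty}=0\}$. Each lies in an analytic set of dimension at most $n-2$. So $S_{t_0}\cap\Gamma$ is finite for $t_0$ outside a thin subset of $\mathbb D$. By (G2), it suffices to work near such a $t_0$.

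The points of $S_{t_0}$ outside $\bigcup O_a$ lie in $\Gamma\cap\Sigma$. They are therefore finitely many interior points. Surround them by disjoint closed balls $B_\nu\subset S_{t_0}$, each contained in some $U'$ and with $\partial B_\nu\cap\Gamma=\emptyset$. Use the same balls in nearby slices.

Near $S_{t_0}\setminus\bigcup\operatorname{int}B_\nu$, form $\nabla^*$ from the connections of $y$-holomorphic frames by a fixed partition of unity. Near $\partial S_{t_0}$, take it patched from the given pair. Near $\partial B_\nu$, take it patched by a function $\chi_\nu$ from the pair $(s^2,s^1)$ of a box with $B_\nu\subset U'$. Then $\operatorname{tr}(K\wedge K)$ is $y$-holomorphic.

For generic $t$ near $t_0$, apply Stokes' theorem with (5.1) and (5.2). By Cartan's Theorem B, (5.3) gives one decomposition on a neighborhood of $B_\nu$. Its two error terms contribute exact forms on $\partial B_\nu$, because $\chi_\nu f_2^{-q}$ and $(1-\chi_\nu)f_1^{-q}$ are smooth there. Thus, with fixed signs,
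$$m_\xi(t)=\pm\int_{S_t\setminus\bigcup B_\nu}\iota_\xi\operatorname{tr}(K\wedge K)\wedge dz_1\wedge dz_2\ \pm\sum_\nu\int_{\partial B_\nu}\frac{R(\xi)}{(f_1f_2)^q}\,\bar\partial\chi_\nu\wedge dz_1\wedge dz_2,$$
where $R,f_1,f_2$ belong to the box chosen for $B_\nu$. By continuity the formula holds for all $t$ near $t_0$. Its right side is $y$-holomorphic. ∎

### 5.5. The slice

*Proof of Theorem 5.1.* By Lemma 5.2, there are $y$-holomorphic frames $e'$ near the closed walls with limits $e_\infty$. Write $e'_i(u)=e_i\,k_i(u)$. Then $k$ is a system with limit $1$, with values in the bounded holomorphic functions on neighborhoods of the closed walls.

Let $\varpi$ be a truncation of Laurent series, a projection of finite rank on $\mathfrak U$. By Cauchy's estimates, the derivatives $\Lambda_i=dk_i(0)\colon\mathfrak U\to\mathfrak U$ have norm at most some $c$. Since the $k_i$ are bounded on larger domains, we can choose $\varpi$ with $\|(1-\varpi)\Lambda_i\|\le1/(2c)$ for all large $i$. The square of $\Lambda_i(1-\varpi)$ then has norm at most $1/2$. So the operators $1-\Lambda_i(1-\varpi)$ have uniformly bounded inverses.

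Since $k_i(0)\to1$, the inverse function theorem gives solutions $w_i\to0$ of
$$w=\big(k_i((1-\varpi)w)-1\big)(1-\varpi w).$$
With $u_i=(1-\varpi)w_i$ and $\zeta_i=-\varpi w_i$, this equation says
$$e_i(u_i)=e_i'(u_i)(1+\zeta_i).\tag{5.4}$$

Now fix $u=u_i$, and consider the convergent sequence $\hat y_i=(y_i(u_i),\zeta_i)$. Its second component lies in a finite-dimensional space. By (5.4), the wall frames are $\hat y$-holomorphic. By Lemmas 5.8 and 5.6, $f_a$, $R$ and $C_{ab}$ are $\hat y$-holomorphic on their whole domains.

Restriction from an intermediate domain to $U'$, or to $U'_a\cap U'_b$, is a compact operator. Hence there is a holomorphic germ $\Theta$ with compact derivative at $\hat y_\infty$ such that
$$\hat y_i=\Theta(\hat y_i)\quad\text{for large }i.$$
The map $\mathrm{id}-\Theta$ has Fredholm derivative. By Lyapunov–Schmidt reduction, its zero set is a finite-dimensional analytic germ.

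Choose a subgerm $Y$ that is minimal among those containing $\hat y_i$ for infinitely many $i$, and discard the other terms. Then $Y$ is irreducible, and each proper subgerm contains only finitely many terms. We may thus replace $Y$ by its normalization. The components $f_a,C_{ab}$ of $y$ are now holomorphic functions on open subsets of $X\times Y$.

The matrices $g_{ab}=f_a^{-r}C_{ab}$ satisfy the cocycle identities at every $\hat y_i$, hence over $Y$. They define a vector bundle on the union of the sets $(U'_a\times Y)\cap\{f_a\ne0\}$.

By Lemma 5.7, the $f_a$ belonging to a given $N$ have a common zero set of codimension at least two in each fiber near $N\times\{\hat y_\infty\}$. Fix one such index $a_0$. The columns of the meromorphic matrices $g_{a_0a}$, for $a$ belonging to $N$, generate a coherent sheaf that agrees with our bundle off this zero set. Since $X\times Y$ is normal, the double duals of these sheaves glue, after shrinking $Y$, to a reflexive sheaf $\mathscr G$ on $X\times Y$.

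The fiber $\mathscr G_{\hat y_i}$ agrees with $E_i$ outside codimension two. It is reflexive for large $i$, because forming duals commutes with restriction to fibers over a dense Zariski open subset of $Y$. Hence $\mathscr G_{\hat y_i}\cong E_i$. ∎

## 6. Compactness

**Lemma 6.1.** *For $1\le j\le l$, let $(Q_{j,i})_i$ be a sequence of quotients of members of a bounded set. If the coefficients of $\sum_jP_{Q_{j,i}}$ are bounded, then all $l$ sequences are bounded after passing to a subsequence.*

*Proof.* We use induction on the largest dimension $d$ of the supports. The coefficients of $m^d$ are nonnegative, hence bounded. For $d=0$ we conclude by Theorem 2.1(3).

For $d>0$, let $Q''_{j,i}\subset Q_{j,i}$ be the largest subsheaf of dimension less than $d$, and let $Q'_{j,i}$ be the quotient. We may assume that the coefficient of $m^{d-1}$ in $P_{Q_{j,i}}$ has a limit $\ell_j\in[-\infty,\infty]$. This coefficient is at least the corresponding one for $Q'_{j,i}$.

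If $\ell_j<\infty$, then $(Q'_{j,i})_i$ is bounded by Theorem 2.1(3), and so $\ell_j>-\infty$. Thus no $\ell_j$ equals $-\infty$. As the sum is bounded, none equals $+\infty$. So all the $Q'_{j,i}$ are bounded.

By Theorem 2.1(2), the $Q''_{j,i}$ satisfy the hypotheses of the lemma. They are bounded along a subsequence by induction, and so are the extensions $Q_{j,i}$. ∎

*Proof of Theorem C.* By Lemma 4.2, it suffices to show that every sequence $[E_i]$ has a convergent subsequence. We first find a bounded subsequence. This is classical for curves, so let $n\ge2$.

Each $E_i$ is torsion-free and slope-semistable. It has a filtration with torsion-free slope-stable factors $E_{j,i}$ of equal slope. We may assume that their number and their ranks $r_j$ are constant. The classes $\xi_{j,i}=c_1(E_{j,i})/r_j-c_1(E_i)/r$ are primitive, and
$$\frac{\Delta(E_i)}r=\sum_j\frac{\Delta(E_{j,i})}{r_j}-\sum_jr_j\,\xi_{j,i}^2\cdot[\omega]^{n-2}.$$
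We have $\Delta(E_{j,i})\ge\Delta(E_{j,i}^{\vee\vee})\ge0$. By the Hodge–Riemann relations, both the $\xi_{j,i}$ and the $\Delta(E_{j,i}^{\vee\vee})$ are bounded. The integral classes $c_1(E_{j,i})$ therefore take finitely many values.

By Theorem 5.1, we may assume that the $E_{j,i}^{\vee\vee}$ are bounded. Apply Lemma 6.1 to the quotients $E_{j,i}^{\vee\vee}/E_{j,i}$. Theorem 2.1(2) then shows that the $E_{j,i}$, and hence the $E_i$, are bounded along a subsequence.

We may now write $E_i\cong\mathscr G_{s_i}$ for a coherent sheaf $\mathscr G$ on $X\times S$ and a convergent sequence $s_i$. As in §5.5, replace $S$ by a minimal germ containing infinitely many terms. Then the $s_i$ eventually avoid every proper analytic subset, and the general fiber is semistable by Theorem 2.1(1).

Resolve the singularities of $S$ and apply Theorem 2.1(4). After shrinking $S$, we obtain a family of semistable sheaves over a proper modification $S'\to S$. For large $i$, its fiber at a point $s_i'$ over $s_i$ is $E_i$. By properness, a subsequence of the $s_i'$ converges. The induced map $S'\to\mathscr M$ is continuous by Theorem A, so the corresponding subsequence of $[E_i]$ converges. ∎

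## References

[At] M. Atiyah, *Instantons in two and four dimensions*, Comm. Math. Phys. 93 (1984).

[Ba] D. Barlet, *Espace analytique réduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie*, Lecture Notes in Math. 482, 1975.

[Bl] J. Block, *Duality and equivalence of module categories in noncommutative geometry*, CRM Proc. Lecture Notes 50, 2010.

[BS] S. Bando and Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

[BSW] J.-M. Bismut, S. Shen and Z. Wei, *Coherent Sheaves, Superconnections, and Riemann–Roch–Grothendieck*, Birkhäuser, 2023.

[Bu] L. Bungart, *Holomorphic functions with values in locally convex spaces and applications to integral formulas*, Trans. Amer. Math. Soc. 111 (1964).

[BuS] N. Buchdahl and G. Schumacher, *An analytic application of geometric invariant theory*, J. Geom. Phys. 165 (2021).

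[CW] X. Chen and R. Wentworth, *Compactness for Ω-Yang–Mills connections*, arXiv:2106.09131.

[Do] A. Douady, *Le problème des modules pour les sous-espaces analytiques compacts d'un espace analytique donné*, Ann. Inst. Fourier 16 (1966).

[Fa] Y. Fan, *Construction of the moduli space of Higgs bundles using analytic methods*, arXiv preprint, April 2020.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[GRT] D. Greb, J. Ross and M. Toma, *Variation of Gieseker moduli spaces via quiver GIT*, Geom. Topol. 20 (2016).

[GT] D. Greb and M. Toma, *Moduli spaces of sheaves that are semistable with respect to a Kähler polarisation*, J. Éc. polytech. Math. 7 (2020).

[HL] P. Heinzner and F. Loose, *Reduction of complex Hamiltonian G-spaces*, Geom. Funct. Anal. 4 (1994).

[HuL] D. Huybrechts and M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.

[LP] L. Le Bruyn and C. Procesi, *Semisimple representations of quivers*, Trans. Amer. Math. Soc. 317 (1990).

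[Ma] B. Malgrange, *Ideals of Differentiable Functions*, Oxford, 1966.

[PS] A. Pressley and G. Segal, *Loop Groups*, Oxford, 1986.

[Ra] R. M. Range, *Holomorphic Functions and Integral Representations in Several Complex Variables*, Springer, 1986.

[Sh] B. Shiffman, *On the removal of singularities of analytic sets*, Michigan Math. J. 15 (1968).

[Te] A. Teleman, *Families of holomorphic bundles*, Commun. Contemp. Math. 10 (2008).

[Ti] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).

[To1] M. Toma, *Compact moduli spaces of stable sheaves over non-algebraic surfaces*, Doc. Math. 6 (2001).

[To2] M. Toma, *Bounded sets of sheaves on Kähler manifolds*, J. Reine Angew. Math. 710 (2016).

[To3] M. Toma, *Properness criteria for families of coherent analytic sheaves*, Algebr. Geom. 7 (2020).

[To4] M. Toma, *Bounded sets of sheaves on relative analytic spaces*, Ann. H. Lebesgue 4 (2021).

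[Tod] Y. Toda, *Moduli stacks of semistable sheaves and representations of Ext-quivers*, Geom. Topol. 22 (2018).

[TT] T. Tao and G. Tian, *A singularity removal theorem for Yang–Mills fields in higher dimensions*, J. Amer. Math. Soc. 17 (2004).

[Wi] H. Widom, *Asymptotic behavior of block Toeplitz matrices and determinants*, Adv. Math. 13 (1974).

[Zh] K. Zhou, *Algebraic limits of Hermitian–Yang–Mills connections on Kähler surfaces*, arXiv:2610.01221.
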